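\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\M}{\mathbb M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Ro}{\mathring R}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{notn}[subsection]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Complete Einstein Metrics on Open Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a manifold of dimension at least four carries a complete Einstein metric of negative scalar curvature whenever it can be built from handles of coindex at least two, finitely or infinitely many. In particular, every compact connected manifold $W$ of dimension at least five with $\pi_1(W,\partial W)=0$ admits a Poincar\'e-Einstein metric. Each handle is modelled on a one-parameter family of solutions of the cohomogeneity one Einstein equations, which we prove to be linearly stable in all dimensions.
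\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{\bf Introduction}

In this paper we use the cohomogeneity one Einstein equations to study the question of which non-compact manifolds admit complete Einstein metrics. No obstruction is known in dimension four or more (cf.\ \cite{Be}), and much of the interest of these equations comes from the examples they provide \cite{BB}, \cite{PP}, \cite{Bo}, \cite{W}.

One way to obtain solutions is to find a first order subsystem. Dancer and Wang \cite{DW1}, \cite{DW2}, \cite{DW3} classified, under natural hypotheses, the superpotentials which give such subsystems in the Ricci-flat case, and found that few principal orbits have one. Even the full system reaches only very special manifolds, namely vector bundles over bases which are homogeneous or already carry an Einstein metric.

When the Einstein constant is negative there are also analytic methods. Cheng and Yau \cite{CY} constructed complete K\"ahler-Einstein metrics on pseudoconvex domains. Graham and Lee \cite{GL}, Biquard \cite{Bi} and Lee \cite{Le} showed how to deform a given Poincar\'e-Einstein metric on a compact manifold with boundary $W$. Anderson \cite{An2} developed the moduli theory of such metrics under the hypothesis $\pi_1(W,\partial W)=0$, leaving open whether the moduli space is non-empty.

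The earlier work closest to ours is that of Mazzeo and Pacard \cite{MP}, who formed boundary connected sums of nondegenerate Poincar\'e-Einstein manifolds. This amounts to attaching handles of index one. Biquard and Rollin \cite{BR} obtained a complex hyperbolic analogue.

We shall attach handles of every index up to $\dim W-2$, along arbitrary framed spheres, and show that the process may be repeated indefinitely. It follows that, from dimension five on, every $W$ with $\pi_1(W,\partial W)=0$ has a Poincar\'e-Einstein metric. We also obtain complete Einstein metrics on all vector bundles of rank at least two and total dimension at least four, with no condition on the base.

Our strategy is to use cohomogeneity one solutions as local models, so that the final metric need have no symmetry. Hyperbolic space may be viewed as a vector bundle over a totally geodesic subspace. We deform it through Einstein metrics until the zero section becomes flat. If this deformation is carried out slowly along a long neck, then the neck can be closed off by a large, nearly flat disc, which becomes the core of a handle. The models are not explicit in general. The main point is that they are nonetheless all linearly stable, so that the resulting approximate solution can be corrected.

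Several of the ingredients have appeared in other settings. For bundles of rank two the models are the Riemannian black hole metrics with hyperbolic or flat horizon. The flat one (see \cite{HM}) was used for Dehn filling by Anderson \cite{An1} and Bamler \cite{Ba}, and metrics of the same form were used by Fine and Premoselli \cite{FP} on branched covers. On the conformal boundary our neck is of the type introduced by Ammann, Dahl and Humbert \cite{ADH} in their study of the Yamabe invariant under surgery.

We fix notation in \S1. The main theorems are stated in \S2, together with a plan of the proof.

\section{\bf Review and notation}

Throughout, manifolds are smooth, and those on which we seek Einstein metrics have dimension $n+1$ with $n\ge3$. We normalise the Einstein equation as
\begin{equation}\label{ein}
\Ric_g+ng=0 .
\end{equation}
A handle or a Morse critical point of index $k$ has {\em coindex} $n+1-k$.

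\begin{notn}
A complete metric has {\em bounded geometry} if its injectivity radius is positive and each covariant derivative of its curvature is bounded. If $w$ is a positive function and $h$ a tensor, we write $h=O(w)$ when $|\nabla^lh|\le C_lw$ for {\em every} $l\ge0$. For sequences we write $h_i=o(w_i)$ when $\sup|\nabla^lh_i|/w_i\to0$ for every $l$. On functions, $\Delta=\operatorname{div}\nabla$.
\end{notn}

The curvature acts on symmetric $2$-tensors by $(\Ro h)_{ij}=R_{ikjl}h^{kl}$, with the sign such that $\Ro g=\Ric$. Let $\lambda$ be the largest eigenvalue of $\Ro$ at each point, so that $\lambda=1$ on hyperbolic space. We consider the operators
\[
P=\nabla^*\nabla-2\Ro,\qquad L=\Delta+2\lambda ,
\]
acting on symmetric $2$-tensors and on functions respectively. If $s$ is a constant and $(P+s)h=f$, then where $h\ne0$ we have, with $e=h/|h|$,
\begin{equation}\label{kato}
(L-s)|h|=|h|\left(|\nabla e|^2+2\lambda-2\langle\Ro e,e\rangle\right)-\langle f,e\rangle\ \ge\ -|f| .
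\end{equation}

\begin{lemma}\label{max}
Let $(M,g)$ have bounded geometry and let $U\subset M$ be open. Suppose $v>0$ is smooth, $|\nabla\log v|$ is bounded, and $(L-s)v\le-\varepsilon v$ on $U$, where $\varepsilon>0$.

$($i$)$ Let $\phi$ be continuous, with $\phi/v$ bounded above. Suppose that on $U\cap\{\phi>0\}$ it is $C^2$ and satisfies $(L-s)\phi\ge-\kappa v$, where $\kappa\ge0$. Then
\[
\sup_M\phi/v\le\max\Big\{\kappa/\varepsilon,\ \sup_{M\setminus U}\phi/v\Big\}.
\]

$($ii$)$ Take $s=0$. Suppose $(P+s')h=0$ for some $s'\ge0$, and that $|h|/v$ is bounded. If $u\ge0$ is smooth, $Lu\le0$ on $U$, and $|h|\le u$ outside $U$, then $|h|\le u$ everywhere.
\end{lemma}

\begin{proof}
On $U\cap\{\phi>0\}$ the function $Q=\phi/v$ satisfies
\[
\Delta Q+2\langle\nabla\log v,\nabla Q\rangle\ge\varepsilon Q-\kappa .
\]
Choose a proper function $\tau\ge0$ with bounded gradient and Laplacian. For $\delta>0$ the function $Q-\delta\tau$ attains its maximum, and the values of $Q$ at the maximum points tend to $\sup Q$ as $\delta\to0$. If (i) fails, these points eventually lie in $U\cap\{\phi>0\}$, and there $\varepsilon Q-\kappa\le C\delta$. This gives $\sup Q\le\kappa/\varepsilon$, a contradiction. For (ii), apply (i) to $\phi=|h|-u$ with $\kappa=0$, using Eq.(\ref{kato}).
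\end{proof}

Let $W$ be a compact manifold each of whose components has non-empty boundary, and let $x$ be a boundary defining function. A {\em Poincar\'e-Einstein metric} on $W$ will mean a solution of Eq.(\ref{ein}) on $\inter W$ of the form
\[
g=x^{-2}\bar g+O(x^{3/2}),
\]
where $\bar g$ is a smooth metric on $W$ and the error is measured using $x^{-2}\bar g$. Such a metric is complete and has bounded geometry. Its {\em conformal infinity} is the conformal class of $\hat g=\bar g|_{\partial W}$. We shall not need finer boundary regularity.

After changing $x$ and the collar, we may assume that near $\partial W$
\begin{equation}\label{normal}
g=x^{-2}(dx^2+\hat g)+O(x^{3/2}).
\end{equation}
Indeed, Eq.(\ref{ein}) forces $|dx|_{\bar g}=1$ on $\partial W$, so $x^{-2}\bar g$ has a geodesic normal form $x^{-2}(dx^2+\hat g+x\hat g_1+\cdots)$ (see \cite{GL}). The next order of the equation reads $(n-1)\hat g_1+(\tr\hat g_1)\hat g=0$, whence $\hat g_1=0$.

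As $x\to0$ we have $\lambda\to1$, and so
\begin{equation}\label{indicial}
x^{-3/2}L(x^{3/2})\longrightarrow 2-\tfrac32\left(n-\tfrac32\right)\le-\tfrac14 .
\end{equation}
This explains the choice of exponent. We call $g$ {\em stable} if, for every $s\ge0$, the equation $(P+s)h=0$ has no nonzero solution with $h=O(x^{3/2})$.

Finally, a conformal class on a closed manifold is {\em positive} if its conformal Laplacian is positive definite, that is, if it contains a metric of positive scalar curvature.

\section{\bf The existence theorems and the strategy of their proof}

Our main results are the following.

\begin{theorem}\label{PE}
Let $W$ be a compact manifold of dimension at least four which has a handle decomposition with all handles of coindex at least two. Then $W$ admits a stable Poincar\'e-Einstein metric. If all the handles have coindex at least three, the conformal infinity may be taken to be positive.
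\end{theorem}

\begin{theorem}\label{open}
Let $M$ be a manifold without boundary, of dimension at least four. Suppose $M$ has a proper Morse function, bounded below, all of whose critical points have coindex at least two. Then $M$ admits a complete Einstein metric with negative scalar curvature and bounded sectional curvature.
\end{theorem}

\begin{theorem}\label{bundle}
Let $E$ be a vector bundle of rank at least two over a closed manifold, with $\dim E\ge4$. Let $G$ be a compact Lie group acting smoothly on $E$ by bundle automorphisms. Then $E$ admits a complete $G$-invariant Einstein metric of negative scalar curvature.
\end{theorem}

\begin{corollary}\label{cor}
$($i$)$ Let $W$ be compact and connected, of dimension at least five. If $\partial W$ is non-empty and connected and $\pi_1(\partial W)\to\pi_1(W)$ is onto, then $W$ admits a Poincar\'e-Einstein metric. If $\dim W\ge6$ and $(W,\partial W)$ is $2$-connected, the conformal infinity may be taken to be positive.

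$($ii$)$ Every closed connected oriented manifold of dimension at least three which is an oriented boundary carries the conformal infinity of a Poincar\'e-Einstein metric.

$($iii$)$ The following admit complete Einstein metrics, provided their dimension is at least four: any vector bundle of rank at least two over any manifold; $N\times\R$ for any connected non-compact $N$; the smooth manifold underlying any Stein manifold.
\end{corollary}

\begin{proof}
Wall \cite{Wa} showed that if $(W,\partial W)$ is $j$-connected and $j\le\dim W-4$, then $W$ is obtained from a collar of $\partial W$ by attaching handles of index greater than $j$. The dual decomposition gives (i).

For (ii), a closed oriented $3$-manifold bounds a ball with $2$-handles attached, by the Lickorish-Wallace theorem. In higher dimensions we make a connected oriented filling simply connected by surgery, and apply (i).

For a vector bundle in (iii), add the squared fibre norm to a Morse exhaustion of the base. A connected non-compact $N$ has a Morse exhaustion without local maxima, so the same construction works for $N\times\R$. A Stein manifold has a strictly plurisubharmonic Morse exhaustion, whose indices are at most half the real dimension.
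\end{proof}

\begin{rmk}
Part (i) applies, for example, to the complement of a ball in any closed simply connected manifold of dimension at least five. Witten and Yau \cite{WY} showed that the two conditions on $\partial W$ in the first statement of (i) are necessary when the conformal infinity is positive.
\end{rmk}

\begin{rmk}
A non-compact cohomogeneity one $G$-manifold with a singular orbit $G/H$ of codimension $p+1\ge2$ has the form $G\times_H\R^{p+1}$. So Theorem \ref{bundle} shows that, from dimension four on, the cohomogeneity one Einstein equations with negative Einstein constant have a complete solution for every such action. No assumption on the isotropy representation is needed.
\end{rmk}

In \S3 we construct the models and prove some inequalities for their sectional curvatures. In \S4 we deduce that a power of one of the warping functions is a supersolution for $L$, and hence that the models are stable. In \S5 we show that an almost Einstein metric whose local limits are all stable can be corrected to an Einstein metric. This already gives Theorem \ref{bundle}.

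Handles are attached in \S6. The new metric is again stable, and is close to the old one on a given compact set, so the construction can be iterated. We treat the sign of the conformal infinity in \S7 and finish the proofs in \S8.

\section{\bf A family of cohomogeneity one solutions}

Fix $k,p\ge1$ with $k+p=n$. For $0\le c\le1$ let $\Hy^k_c$ be the simply connected $k$-dimensional space form of curvature $-c^2$ (a line if $k=1$). On $\M_c=\R^{p+1}\times\Hy^k_c$ we consider metrics
\[
G_c=dr^2+a(r)^2g_{S^p}+b(r)^2g_{\Hy^k_c},
\]
where $g_{S^p}$ is the unit round metric, $a$ is odd, $b$ is even, and $a'(0)=b(0)=1$. Put $A=a'/a$, $B=b'/b$ and $H=pA+kB$. Then Eq.(\ref{ein}) becomes
\begin{align}
A'+HA&=n+(p-1)a^{-2},\label{ea}\\
B'+HB&=n-(k-1)c^2b^{-2},\label{eb}\\
p\,a''/a+k\,b''/b&=n.\label{er}
\end{align}

This is a singular initial value problem of the kind solved in \cite{EW}. In the unknowns $\log(a/r)$ and $\log b$, Eqs.(\ref{ea}), (\ref{eb}) form a regular singular system with no positive indicial roots. They therefore have a unique local solution of the required form, and it depends smoothly on $(r,c)$. By the Bianchi identity, the difference of the two sides of Eq.(\ref{er}) is a constant multiple of $(a^pb^k)^{-2}$. It is bounded near $r=0$, so it vanishes.

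If $c=1$ or $k=1$, then $a=\sinh r$, $b=\cosh r$, and $\M_c$ is hyperbolic space.

We measure the deviation from constant curvature by
\[
T=b''/b-1,\qquad Z=AB-1,\qquad Y=1-B^2-c^2b^{-2},\qquad X=1-A^2+a^{-2}.
\]
The curvature operator is diagonal in the basis $e_i\wedge e_j$ given by an adapted orthonormal frame. Label the radial, sphere and base directions by $r,a,b$. By Eq.(\ref{er}), the sectional curvatures $K$ are as follows:
\[
\begin{array}{|c|c|c|c|c|c|}\hline
\text{plane}&ra&aa&bb&rb&ab\\ \hline
K+1&kT/p&X&Y&-T&-Z\\ \hline
\end{array}
\]
(The second column is absent if $p=1$, and the third if $k=1$.) Eqs.(\ref{eb}) and (\ref{ea}) become
\begin{equation}\label{lin}
T+pZ=(k-1)Y,\qquad (p-1)X=k(Z-T/p).
\end{equation}

\begin{lemma}\label{ode}
The solution exists for all $r\ge0$. It satisfies $a\le\sinh r$, $\cosh r\le b\le e^r$, and
\[
0\le T\le Z,\qquad 2Z\le(k-1)Y,\qquad 0\le Y\le b^{-2}.
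\]
\end{lemma}

\begin{proof}
This is clear if $c=1$ or $k=1$, so assume $c<1$ and $k\ge2$. We work on the maximal interval of existence.

By Eq.(\ref{eb}), $(a^pb^kB)'>0$ as long as $b\ge1$. Hence $B>0$ and $b>1$ for $r>0$. Subtracting Eq.(\ref{eb}) from Eq.(\ref{ea}) gives $(a^pb^k(A-B))'\ge0$. As $A>B$ near $r=0$, we have $A>B$ throughout.

Differentiating the definitions of $Y$ and $Z$, we find
\begin{equation}\label{YZ}
Y'=-2B(Y+T),\qquad Z'=-A(Z-T)-B(Z+kT/p).
\end{equation}
Set $N=Z-T$. Using Eq.(\ref{YZ}) and the first relation in Eq.(\ref{lin}), we obtain
\[
T'=p(A-B)N-nBT,\qquad N'=\big((p-1)B-(p+1)A\big)N+n(1-1/p)BT.
\]
Equivalently,
\begin{equation}\label{TN}
(b^nT)'=p(A-B)\,b^nN,\qquad (a^{p+1}b^{1-p}N)'=n(1-1/p)\,a^{p+1}b^{1-p}BT.
\end{equation}
At $r=0$ we have $N=0$ and $T=(k-1)(1-c^2)/(p+1)>0$. As long as $T>0$, the second equation shows that $N\ge0$, and the first then shows that $b^nT$ is non-decreasing. So $0<T\le Z$ throughout.

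If $p=1$ then $N=0$, and Eq.(\ref{lin}) gives $2Z=(k-1)Y$. If $p\ge2$ it gives $2Z\le(k-1)Y$. In particular $Y>0$. Also $(b^2Y)'=-2b^2BT\le0$, so $Y\le b^{-2}$.

Finally, $Y>0$ implies $B<1$, while $T>0$ implies $b''\ge b$ and $a''\le a$. This gives the stated bounds on $a$ and $b$. As $a',b'$ are positive and bounded on bounded intervals, the solution is global.
\end{proof}

Thus $G_c$ is complete, and $|K+1|\le Ce^{-2r}$ with $C$ depending only on $n$. We let $C_n$ be a bound for $|\Rm|$ on all the models of dimension $n+1$. We write $a_c,b_c$ when we need to indicate the parameter.

\begin{lemma}\label{asym}
There are smooth functions $\alpha,\beta$ of $c\in[0,1]$, with $0<\alpha\le1\le\beta$, such that for $r\ge1$
\[
a_c/\cosh r=\alpha(c)+O(e^{-2r}),\qquad b_c/\cosh r=\beta(c)+O(e^{-2r}).
\]
These estimates are uniform in $c$, and hold for all derivatives in $r$ and $c$.
\end{lemma}

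\begin{proof}
Let $y=(A-1,B-1,a^{-2},c^2b^{-2})$. We have $0\le1-B^2\le2b^{-2}$ and $A=(1+Z)/B$, and $a/b$ is increasing. So Lemma \ref{ode} gives $|y|\le Ce^{-2r}$ for $r\ge1$.

By Eqs.(\ref{ea}), (\ref{eb}), $y$ satisfies an autonomous polynomial system. Its linearisation at $0$ is diagonalisable, with eigenvalues $-2,-2,-n,-2n$. Differentiating the system repeatedly in $c$ and applying Gronwall's inequality, we get the same decay for all derivatives of $y$. Now integrate $A-\tanh r$ and $B-\tanh r$. The inequalities for $\alpha,\beta$ come from Lemma \ref{ode}.
\end{proof}

\section{\bf Stability of the models}

When $k$ is large compared with $p$, the models can have large positive curvature near $r=0$. We therefore cannot appeal to the usual stability results for negatively curved metrics. Instead we have the following.

\begin{prop}\label{barrier}
On $\M_c$ we have $L(b^{-k})\le0$.
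\end{prop}

\begin{proof}
We first estimate $\lambda$. In an adapted orthonormal frame put $V_{ij}=K_{ij}+1$ for $i\ne j$. The Einstein equation says that $\sum_{j\ne i}V_{ij}=0$. Hence
\begin{align*}
\langle\Ro h,h\rangle&=\sum_{i\ne j}K_{ij}(h_{ii}h_{jj}-h_{ij}^2)\\
&=|h|^2-(\tr h)^2-\sum_{i<j}V_{ij}\left((h_{ii}-h_{jj})^2+2h_{ij}^2\right).
\end{align*}
Lemma \ref{ode}, Eq.(\ref{lin}) and the table show that $-V_{ij}\le Z$ for all $i\neq j$. Moreover, the sum of $(h_{ii}-h_{jj})^2+2h_{ij}^2$ over $i<j$ is at most $(n+1)|h|^2$. So
\begin{equation}\label{lam}
\lambda\le1+(n+1)Z\le1+\tfrac12(n+1)(k-1)Y .
\end{equation}

Next, Eq.(\ref{eb}) can be written as $B'+HB=p+1+(k-1)(Y+B^2)$. Since $B^2\le1-Y$, we get
\begin{align*}
b^k\Delta(b^{-k})&=-k(B'+HB)+k^2B^2\\
&=-k(p+1)-k(k-1)Y+kB^2\ \le\ -kp-k^2Y .
\end{align*}
Combining this with Eq.(\ref{lam}) and using $n=k+p$, we find
\[
b^kL(b^{-k})\le-(kp-2)(1-Y)-(p-1)Y .
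\]
The right-hand side is nonpositive, because $0\le Y\le1$ and $k+p\ge3$ forces $kp\ge2$.
\end{proof}

On $\M_c$ we shall use the weight $w=(\cosh r)^{-3/2}$. As $r\to\infty$ we have $H\to n$ and $\lambda\to1$. So, as in Eq.(\ref{indicial}), there is an $R$ independent of $c$ with $Lw\le-w/8$ for $r\ge R$. On hyperbolic space $\M_1$ we have everywhere
\begin{equation}\label{hypw}
\frac{Lw}{w}=2-\frac{3(p+1)}{2\cosh^2r}-\frac32\Big(n-\frac32\Big)\tanh^2r\le-\frac14 .
\end{equation}

\begin{theorem}\label{vanish}
Let $s\ge0$. If $(P+s)h=0$ on $\M_c$ and $|h|/w$ is bounded, then $h=0$.
\end{theorem}

\begin{proof}
Let $u=b^{-k}$ and $m=\sup_{r\le R}|h|/u$. By Prop \ref{barrier} and Lemma \ref{max}(ii), with $U=\{r>R\}$ and $v=w$, we have $|h|\le mu$ everywhere.

Suppose $m>0$. The isometry group of $\Hy^k_c$ acts cocompactly on $\{r\le R\}$. After translating $h$ and passing to a limit by interior elliptic estimates, we may assume that $|h|=mu$ at some point. Where it is positive, $Q=|h|/u$ satisfies
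\[
\Delta Q+2\langle\nabla\log u,\nabla Q\rangle\ge0.
\]
So $Q\equiv m$ by the strong maximum principle, and hence $L|h|\le0$.

Eq.(\ref{kato}) now shows that $e=h/|h|$ is parallel and that $\langle\Ro e,e\rangle=\lambda$. For large $r$ all sectional curvatures are negative, so the metric is not locally a product, and $e$ is a multiple of $G_c$. But then $\langle\Ro e,e\rangle=-n$, whereas $\lambda\to1$ at infinity. This is a contradiction.
\end{proof}

\section{\bf From approximate to exact solutions}

We consider a sequence $(M_i,g_i)$ with uniformly bounded geometry. We are also given uniformly bounded positive functions $w_i$ on $M_i$, such that $\nabla\log w_i=O(1)$ uniformly in $i$.

\begin{prop}\label{perturb}
Assume the following.

$($a$)$ $\Ric_{g_i}+ng_i=o(w_i)$.

$($b$)$ There are $\varepsilon,w_0>0$ such that $Lw_i\le-\varepsilon w_i$ on $\{w_i<w_0\}$ for all large $i$.

$($c$)$ Let $(M_\infty,g_\infty,w_\infty)$ be any smooth pointed limit of a subsequence, based at points where $w_i\ge w_0$. If $s\ge0$, $(P+s)h=0$ on $M_\infty$, and $|h|/w_\infty$ is bounded, then $h=0$.

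Then for large $i$ there is a solution $g_i'=g_i+o(w_i)$ of Eq.$($\ref{ein}$)$. For $g_i'$, the equation $(P+s)h=0$ with $s\ge0$ has no nonzero solution with $h=O(w_i)$. Any isometry of $g_i$ which preserves $w_i$ also preserves $g_i'$.
\end{prop}

\begin{proof}
(A) Write $\|h\|_l$ for the $C^{l,1/2}$ norm of $h/w_i$. Choose $s_0>2\sup\lambda+1$ such that $(L-s_0)w_i\le-w_i$ on $M_i$ for all $i$. We claim that there is a constant $C$ such that, for large $i$ and all $h$ with $\|h\|_2$ finite,
\begin{equation}\label{apriori}
\|h\|_2\le C\|(P+s)h\|_0,\qquad 0\le s\le s_0 .
\end{equation}

If not, then along a subsequence there are $h_i$ and $s_i\to s$ with $\|h_i\|_2=1$ and $\|(P+s_i)h_i\|_0\to0$. By the Schauder estimates, $\sup|h_i|/w_i$ is bounded away from zero. Apply Lemma \ref{max}(i) to $|h_i|$ with $U=\{w_i<w_0\}$. We obtain points at which $w_i\ge w_0$ and $|h_i|/w_i$ is bounded away from zero. A subsequential limit based at these points contradicts (c), and the claim follows.

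Given $f$ with $\|f\|_0$ finite, we can solve $(P+s_0)h=f$ with zero boundary values on any smooth bounded domain, since the operator is coercive. Lemma \ref{max}(i) gives $|h|\le\|f\|_0w_i$. Exhausting $M_i$, we see that $P+s_0$ is onto. By Eq.(\ref{apriori}) and the method of continuity, $P$ is invertible, with inverse bounded independently of $i$.

(B) We use the Bianchi gauge, as in \cite{Bi}. Let $\mathcal B_gh=-\operatorname{div}_gh+\frac12d\tr_gh$, and let $\delta_g^*$ be the symmetrised covariant derivative on $1$-forms. With $g=g_i$, set
\[
\Phi(h)=\Ric_{g+h}+n(g+h)+\delta^*_{g+h}\mathcal B_gh .
\]
Then $\Phi(0)=\Ric_g+ng$, and the linearisation is given by
\[
2\,d\Phi_0(h)=Ph+\Phi(0)\circ h+h\circ\Phi(0).
\]
As $w_i$ is uniformly bounded, the remainder $\mathcal N=\Phi-\Phi(0)-d\Phi_0$ satisfies
\[
\|\mathcal N(h)-\mathcal N(\tilde h)\|_0\le C(\|h\|_2+\|\tilde h\|_2)\|h-\tilde h\|_2
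\]
for small $h,\tilde h$. By (a), (A) and the contraction principle, $\Phi$ has a unique zero $h_i$ in a small ball of fixed radius, and $\|h_i\|_2\to0$. Interior elliptic regularity gives $h_i=o(w_i)$. Uniqueness gives the statement about isometries.

Let $g'=g_i+h_i$ and $\xi=\mathcal B_{g_i}h_i$. Applying $\mathcal B_{g'}$ to $\Phi(h_i)=0$ gives $\nabla^*\nabla\xi=\Ric_{g'}(\xi)$. For large $i$ we have $\Ric_{g'}\le-g'$, so $\Delta|\xi|^2\ge2|\xi|^2$. Since $\xi$ is bounded, the argument of Lemma \ref{max} shows that $\xi=0$. Hence $g'$ satisfies Eq.(\ref{ein}).

(C) The sequence $g_i'$ again satisfies (a)--(c), with a smaller $\varepsilon$. So (A) applies to it, and $P+s$ is injective for $0\le s\le s_0$. For $s\ge s_0$, injectivity follows from Lemma \ref{max}(i) with $U=M_i$.
\end{proof}

\begin{rmk}\label{ends}
The following observation will be used to check (a) and (b). Suppose that on $\{r\ge1\}$ we have, uniformly in $i$,
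\[
g_i=dr^2+(\cosh r)^2\,\hat g_i+O(e^{-2r}),\qquad w_i=(\cosh r)^{-3/2},
\]
where the cross-sectional metrics $\hat g_i$ have uniformly bounded geometry. By the warped product formulae, the curvature tensor of $g_i$ differs from that of constant curvature $-1$ by $O(e^{-2r})$, and $\Delta r=n+O(e^{-2r})$. This gives (b). It also gives $(\Ric_{g_i}+ng_i)/w_i=O(e^{-r/2})$. So (a) holds provided that $\Ric_{g_i}+ng_i=o(1)$ on each set $\{r\le r_0\}$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{bundle}]
Let $E$ have rank $p+1$ and base $\Sigma$ of dimension $k$. If $k=0$ we take hyperbolic space, so assume $k\ge1$. Choose a metric $\sigma$ on $\Sigma$, a fibre metric and a compatible connection, all $G$-invariant. Using the connection, define
\[
g_i=dr^2+a_0(r)^2g_{S^p}+b_0(r)^2\,i^2\sigma,\qquad w_i=(\cosh r)^{-3/2}.
\]
Measured with $i^2\sigma$, the curvatures of the base and of the connection tend to zero with all derivatives. So every pointed limit based in $\{r\le r_0\}$ is $\M_0$. Lemma \ref{asym} and Remark \ref{ends} give (a) and (b), and Theorem \ref{vanish} gives (c). Now apply Prop \ref{perturb}.
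\end{proof}

\section{\bf Attaching a handle}

\begin{theorem}\label{handle}
Let $g$ be a stable Poincar\'e-Einstein metric on $W$, and let $W'$ be obtained from $W$ by attaching a handle of index $k$, where $1\le k\le n-1$. Let $\mathcal K\subset\inter W$ be compact. Then there are stable Poincar\'e-Einstein metrics $g_i'$ on $W'$ which converge smoothly to $g$ on $\mathcal K$ and satisfy
\[
\limsup_{i\to\infty}\ \sup|\Rm_{g_i'}|\le\max\{\sup|\Rm_g|,\ C_n\}.
\]
\end{theorem}

\begin{proof}
Let $p=n-k$. Fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.

\smallskip
(A) {\em Coordinates near the attaching sphere.} Write $g$ as in Eq.(\ref{normal}). Let $S\cong S^{k-1}$ be the attaching sphere in $\partial W$, and let $\gamma$ be the metric induced on it by $\hat g$. After an isotopy, the attaching map is given by an orthonormal framing and the normal exponential map. In the resulting coordinates $(y,z)\in S\times\R^{p+1}$ we have
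\[
\hat g=\gamma+|dz|^2+\eta,
\]
where the smooth tensor $\eta$ vanishes at $z=0$.

Let $\rho=(x^2+|z|^2)^{1/2}$. After rescaling $x$ and $\hat g$, we may assume that our coordinates are defined for $\rho<2$. We extend $\rho$ from $\{\rho\le1\}$ to a smooth function on $W\setminus S$ which is greater than $1$ elsewhere, and put
\[
w=(x/\rho)^{3/2}.
\]
On $\{\rho<1\}$ define $t$ and $r$ by
\[
\rho=e^{-t},\qquad x=\rho/\cosh r,\qquad |z|=\rho\tanh r .
\]
The map $(t,\,y,\,rz/|z|)$ identifies this part of $\inter W$ with $(0,\infty)\times S\times\R^{p+1}$. Here $w=(\cosh r)^{-3/2}$, and
\begin{equation}\label{near}
g=g_*+x^{-2}\eta+O(x^{3/2})=g_*+O(\rho),
\end{equation}
where
\[
g_*=\frac{dx^2+|dz|^2+\gamma}{x^2}=dr^2+(\sinh r)^2g_{S^p}+(\cosh r)^2(dt^2+e^{2t}\gamma).
\]
As $t\to\infty$ the metric $dt^2+e^{2t}\gamma$ converges locally to $\Hy^k_1$, so $g_*$ converges locally to hyperbolic space. By Eqs.(\ref{hypw}) and (\ref{near}) we have $Lw\le-w/8$ on $\{\rho\le\rho_0\}$ for some $\rho_0>0$. On $\{\rho\ge\rho_0\}$ the function $w$ is a smooth positive multiple of $x^{3/2}$, so the limit in Eq.(\ref{indicial}) applies to it. Hence there is an $x_0>0$ such that
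\begin{equation}\label{old}
Lw\le-w/8\quad\text{and}\quad L(x^{3/2})\le0\qquad\text{on }\{x<x_0\}.
\end{equation}

\smallskip
(B) {\em The core of the handle.} For a large integer $i$, set
\[
c(t)=\chi(t/i-2),\qquad \psi(t)=\int_0^tc,\qquad
\gamma_t=\chi(t/i-3)\,\gamma+\big(1-\chi(t/i-3)\big)g_{S^{k-1}} .
\]
On $[i+1,5i]\times S$ consider the metric
\[
\sigma_i=dt^2+e^{2\psi(t)}\gamma_t.
\]
It equals $dt^2+e^{2t}\gamma$ for $t\le2i$. For $t\ge4i$ it is a round cylinder of radius $\ell_i=e^{\psi(3i)}\ge e^{2i}$. Fix a metric on the $k$-disc which is a unit round cylinder near the boundary. Multiply it by $\ell_i^2$, attach it at $t=5i$, and extend $c$ by zero.

We obtain a disc $(D_i,\sigma_i)$ and a function $c:D_i\to[0,1]$ with $dc=o(1)$. Along any sequence of points of $D_i$ at which $c\to c_\infty$, the metrics $\sigma_i$ converge locally to $\Hy^k_{c_\infty}$. To see this, note that the cross-sections become flat since $\psi\ge i$, that $\psi'=c$, and that the $t$-derivatives of $c$ and $\gamma_t$ tend to zero. So on the cylinder the limit is $dt^2+e^{2c_\infty t}g_{\R^{k-1}}$, and on the cap it is flat.

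\smallskip
(C) {\em The approximate solution.} Let $M_i$ be the union of $\inter W\cap\{\rho\ge e^{-i-1}\}$ and $D_i\times\R^{p+1}$, glued along $\{t=i+1\}$. Define
\[
g_i=\begin{cases}
g&\text{on }\{\rho\ge e^{-i}\},\\
g_*+\chi(t-i)(g-g_*)&\text{on }\{i\le t\le i+1\},\\
dr^2+a_c(r)^2g_{S^p}+b_c(r)^2\sigma_i&\text{on }D_i\times\R^{p+1}.
\end{cases}
\]
The third expression equals $g_*$ for $t\le2i$, so $g_i$ is smooth. Let $w_i$ equal $w$ on the first two pieces and $(\cosh r)^{-3/2}$ on the third. By Eq.(\ref{near}), (B) and Lemma \ref{asym}, the $g_i$ have uniformly bounded geometry and $\nabla\log w_i=O(1)$.

Compactify $\R^{p+1}$ to a closed ball using the coordinate $e^{-r}$. Where $t$ is bounded, this is compatible with the smooth structure of $W$. So $M_i$ is the interior of a compact manifold $W_i$. For fixed $i$, Lemma \ref{asym} shows that $g_i$ has the form $x^{-2}\bar g+O(x^{3/2})$ on $W_i$, and $w_i^{2/3}$ is a boundary defining function.

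The part of $W$ which we removed is the product of $S$ with a half-ball of dimension $p+2$. After smoothing the corner, what remains is a copy of $W$. In its boundary, the product of $S$ with the hemisphere is the framed neighbourhood of the attaching sphere. We have attached $D^k\times D^{p+1}$ along this neighbourhood. Hence $W_i$ is diffeomorphic to $W'$, and for large $i$ the diffeomorphism may be taken to be the identity near $\mathcal K$.

\smallskip
(D) {\em The error.} We check condition (a) of Prop \ref{perturb}. On the first piece there is no error. On the third piece, all local limits with $r$ bounded are parts of the Einstein manifolds $\M_{c_\infty}$, by (B). So Lemma \ref{asym} and Remark \ref{ends} apply.

On the second piece, the term $O(x^{3/2})=O(\rho^{3/2}w)$ in Eq.(\ref{near}) contributes $o(w_i)$. The rest of the metric is $x^{-2}\bar g$, with
\[
\bar g=dx^2+|dz|^2+\gamma+\chi(t-i)\,\eta .
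\]
Take coordinates for $y$ centred at any point of $S$, and dilate $(x,y,z)$ by the factor $e^i$, rescaling $\bar g$ accordingly. Our region becomes $e^{-2}\le x^2+|z|^2\le1$. On it, $x$ is comparable to $1/\cosh r$, and $\bar g$ converges smoothly to a metric with constant coefficients. Since $|dx|_{\bar g}=1$, the conformal change formula gives
\[
\Ric_{x^{-2}\bar g}+nx^{-2}\bar g=\Ric_{\bar g}+(n-1)x^{-1}\bar\nabla^2x+x^{-1}(\bar\Delta x)\,\bar g .
\]
Now $\bar\nabla^2x=\frac12\partial_x\bar g$, and the coefficients of $\bar g$ are even in $x$. So the right-hand side tends to zero smoothly up to $x=0$. Measured with $x^{-2}\bar g$ it is therefore $o(x^2)$ in the dilated coordinates, and hence $o(w_i)$.

\smallskip
(E) {\em The limits.} Condition (b) follows from Eq.(\ref{old}) on the first piece, from Eqs.(\ref{hypw}) and (\ref{near}) on the second, and from Remark \ref{ends} on the third.

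For (c), consider base points at which $w_i\ge w_0$. After passing to a subsequence, there are two possibilities.

The first is that $r$ is bounded, and the points either lie in the handle or satisfy $\rho\to0$. The limit is then some $\M_c$ with the weight $(\cosh r)^{-3/2}$, and Theorem \ref{vanish} applies.

The second is that the points stay in a compact subset of $\inter W$. The limit is then a component of $(\inter W,g)$ with the weight $w$. Suppose that $(P+s)h=0$ there, with $|h|/w$ bounded. Choose $C$ such that $|h|\le Cx^{3/2}$ on the compact set $\{x\ge x_0\}$. By Eq.(\ref{old}) and Lemma \ref{max}(ii), this inequality holds everywhere. Elliptic estimates give $h=O(x^{3/2})$, and so $h=0$ because $g$ is stable.

Prop \ref{perturb} now yields Einstein metrics $g_i'=g_i+o(w_i)$. By (C) they are stable Poincar\'e-Einstein metrics on $W'$, and they converge to $g$ on $\mathcal K$. The curvature bound follows from the above list of limits, since the sectional curvatures tend to $-1$ along any sequence of points where $w_i\to0$.
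\end{proof}

\section{\bf The conformal infinity}

The next result is an analogue of the surgery theorems of \cite{GrL} and \cite{ADH} for the particular conformal classes produced above.

\begin{prop}\label{yamabe}
In Theorem \ref{handle}, suppose that $k\le n-2$ and that the conformal infinity of $g$ is positive. Then so is that of $g_i'$ for large $i$.
\end{prop}

\begin{proof}
Let $\nu=4(n-1)/(n-2)$, and for a metric $\hat g$ write
\[
\mathcal E_{\hat g}(u)=\int\big(\nu|\nabla u|^2+\operatorname{scal}_{\hat g}u^2\big)\,dv_{\hat g}.
\]
The conformal infinity of $g_i'$ is that of $g_i$. It is represented by the limit $\hat g_i$ of $w_i^{4/3}g_i$ on the boundary. This equals $\rho^{-2}\hat g$ for $\rho\ge e^{-i}$, and it equals $\alpha(c)^2g_{S^p}+\beta(c)^2\sigma_i$ on $D_i\times S^p$.

Suppose first that $u$ is supported in $\{\rho\ge e^{-i}\}$. By positivity, $\mathcal E_{\hat g}$ controls the squared $H^1$ norm on $\partial W$. As $S$ has codimension $p+1\ge3$, Hardy's inequality gives $\mathcal E_{\hat g}(v)\ge\varepsilon\int\rho^{-2}v^2\,dv_{\hat g}$ for some $\varepsilon\in(0,\frac12)$. Taking $v=\rho^{1-n/2}u$ and using conformal invariance, we get
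\begin{equation}\label{coerce}
\mathcal E_{\hat g_i}(u)\ge\varepsilon\int u^2\,dv_{\hat g_i}.
\end{equation}

Suppose next that $u$ is supported in the union of $\{t\ge i/2\}$ and the cap. We set $c=1$ for $t\le i+1$, noting that $\alpha(1)=\beta(1)=1$. In this region
\[
\operatorname{scal}_{\hat g_i}=\frac{p(p-1)}{\alpha^2}-\frac{k(k-1)c^2}{\beta^2}+o(1).
\]
Let $V=\frac12(k-1)c\,\beta^{-2}\partial_t$, extended by zero over the cap. Expanding $\int|\nabla u+uV|^2\ge0$ gives
\[
\int|\nabla u|^2\ge\int(\operatorname{div}V-|V|^2)u^2=\int\Big(\frac{(k-1)^2c^2}{4\beta^2}+o(1)\Big)u^2 .
\]
Since $(n-1)(k-1)-k(n-2)=1-p$, it follows that
\[
\mathcal E_{\hat g_i}(u)\ge\int\Big((p-1)\Big(\frac{p}{\alpha^2}-\frac{k-1}{n-2}\,\frac{c^2}{\beta^2}\Big)+o(1)\Big)u^2 .
\]
As $\alpha\le1\le\beta$ and $c\le1$, the coefficient is at least $(p-1)^2+o(1)$. So Eq.(\ref{coerce}) holds in this case too, for large $i$.

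Finally, choose functions $\chi_1,\chi_2$ supported in these two regions, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_j|\le C/i$. For any $u$ we have
\[
\mathcal E_{\hat g_i}(u)=\sum_j\Big(\mathcal E_{\hat g_i}(\chi_ju)-\nu\int|\nabla\chi_j|^2u^2\Big)\ge\big(\varepsilon-C'i^{-2}\big)\int u^2 ,
\]
which proves the result.
\end{proof}

\section{\bf Completing the proofs}

\begin{proof}[Proof of Theorem \ref{PE}]
Hyperbolic space is a Poincar\'e-Einstein metric on the ball, with positive conformal infinity. It is stable by Theorem \ref{vanish} with $c=1$, because $x^{3/2}\le Cw$ there. So a handle of index zero may be added by taking the disjoint union with hyperbolic space. The result now follows by induction on the number of handles, using Theorem \ref{handle} and Prop \ref{yamabe}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
If there are finitely many critical points, then $M$ is diffeomorphic to the interior of a large sublevel set, and Theorem \ref{PE} applies. Otherwise we may assume that the critical values are distinct. We then have an exhaustion of $M$ by compact sublevel sets $W_1\subset W_2\subset\cdots$, where $W_1$ is a ball and $W_{j+1}$ is obtained from $W_j$ by adding a collar and one handle. Put $W_0=\emptyset$, and fix a background metric on $M$.

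We choose inductively stable Poincar\'e-Einstein metrics $g_j$ on $W_j$ with $\sup|\Rm_{g_j}|<C_n+1$, starting from the hyperbolic metric. Given $g_j$, let $\mathcal K_j\subset\inter W_j$ be a compact domain containing all points within $g_j$-distance $2$ of $W_{j-1}$. By Theorem \ref{handle}, or by disjoint union if the index is zero, we can choose $g_{j+1}$ such that on $\mathcal K_j$
\[
e^{-2^{-j}}g_j\le g_{j+1}\le e^{2^{-j}}g_j,\qquad \|g_{j+1}-g_j\|_{C^j}\le2^{-j}.
\]

The sets $\mathcal K_j$ increase and exhaust $M$. So the $g_j$ converge smoothly on compact sets to a metric $g$, which satisfies Eq.(\ref{ein}) and $|\Rm_g|\le C_n+1$. Moreover $g\ge e^{-1}g_j$ on $\mathcal K_j$. Hence any path from $W_{j-1}$ to $\partial W_j$ has $g$-length at least $1$. Every divergent path therefore has infinite length, and $g$ is complete.
\end{proof}

\medskip
\noindent{\bf Concluding remarks.}

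\smallskip
1. The sign of the Einstein constant in our theorems cannot be changed. For example, the product of $\R^2$ with a closed surface of genus two has a fundamental group of exponential growth. It therefore admits no complete metric of nonnegative Ricci curvature.

\smallskip
2. Every connected open manifold has a Morse exhaustion with all critical points of coindex at least one. So handles of coindex one are all that separates Theorem \ref{open} from the statement that every open manifold of dimension at least four has a complete Einstein metric. We do not know whether that statement is true. Our method does not apply to such handles, because a totally geodesic hypersurface in a solution of Eq.(\ref{ein}) has scalar curvature $-n(n-1)$. When $p=0$, the only model is thus the one with $c=1$.

\begin{thebibliography}{DW3}

\bibitem[ADH]{ADH} B. Ammann, M. Dahl and E. Humbert, {\em Smooth Yamabe invariant and surgery}, J. Differential Geom. {\bf 94} (2013), 1--58.

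\bibitem[An1]{An1} M. T. Anderson, {\em Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. {\bf 73} (2006), 219--261.

\bibitem[An2]{An2} M. T. Anderson, {\em Einstein metrics with prescribed conformal infinity on $4$-manifolds}, Geom. Funct. Anal. {\bf 18} (2008), 305--366.

\bibitem[Ba]{Ba} R. Bamler, {\em Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. {\bf 14} (2012), 887--909.

\bibitem[BB]{BB} L. B\'erard-Bergery, {\em Sur de nouvelles vari\'et\'es riemanniennes d'Einstein}, Institut \'Elie Cartan {\bf 6}, Nancy (1982), 1--60.

\bibitem[Be]{Be} A. L. Besse, {\em Einstein Manifolds}, Springer, 1987.

\bibitem[Bi]{Bi} O. Biquard, {\em M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque {\bf 265} (2000).

\bibitem[BR]{BR} O. Biquard and Y. Rollin, {\em Wormholes in ACH Einstein manifolds}, Trans. Amer. Math. Soc. {\bf 361} (2009), 2021--2046.

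\bibitem[Bo]{Bo} C. B\"ohm, {\em Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France {\bf 127} (1999), 135--177.

\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau, {\em On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. {\bf 33} (1980), 507--544.

\bibitem[DW1]{DW1} A. Dancer and M. Wang, {\em Superpotentials and the cohomogeneity one Einstein equations}, Comm. Math. Phys. {\bf 260} (2005), 75--115.

\bibitem[DW2]{DW2} A. Dancer and M. Wang, {\em Classification of superpotentials}, arXiv:0704.0210.

\bibitem[DW3]{DW3} A. Dancer and M. Wang, {\em Classifying superpotentials: three summands case}, arXiv:0909.1975.

\bibitem[EW]{EW} J.-H. Eschenburg and M. Wang, {\em The initial value problem for cohomogeneity one Einstein metrics}, J. Geom. Anal. {\bf 10} (2000), 109--137.

\bibitem[FP]{FP} J. Fine and B. Premoselli, {\em Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. {\bf 33} (2020), 991--1038.

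\bibitem[GL]{GL} C. R. Graham and J. M. Lee, {\em Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. {\bf 87} (1991), 186--225.

\bibitem[GrL]{GrL} M. Gromov and H. B. Lawson, {\em The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. {\bf 111} (1980), 423--434.

\bibitem[HM]{HM} G. T. Horowitz and R. C. Myers, {\em The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D {\bf 59} (1999), 026005.

\bibitem[Le]{Le} J. M. Lee, {\em Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. {\bf 183} (2006), no. 864.

\bibitem[MP]{MP} R. Mazzeo and F. Pacard, {\em Maskit combinations of Poincar\'e-Einstein metrics}, Adv. Math. {\bf 204} (2006), 379--412.

\bibitem[PP]{PP} D. N. Page and C. N. Pope, {\em Inhomogeneous Einstein metrics on complex line bundles}, Classical Quantum Gravity {\bf 4} (1987), 213--225.

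\bibitem[Wa]{Wa} C. T. C. Wall, {\em Geometrical connectivity I}, J. London Math. Soc. (2) {\bf 3} (1971), 597--604.

\bibitem[W]{W} M. Wang, {\em Einstein metrics from symmetry and bundle constructions: a sequel}, arXiv:1208.4736.

\bibitem[WY]{WY} E. Witten and S.-T. Yau, {\em Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. {\bf 3} (1999), 1635--1655.

\end{thebibliography}

\end{document}
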